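\documentclass{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\def\Q{\mathbb{Q}} \def\Z{\mathbb{Z}} \def\R{\mathbb{R}} \def\C{\mathbb{C}}
\def\F{\mathbb{F}} \def\A{\mathbb{A}} \def\Qbar{\overline{\Q}}
\def\wh{\widehat} \def\wt{\widetilde} \def\ab{\mathrm{ab}}
\def\calA{\mathcal{A}} \def\calC{\mathcal{C}} \def\calE{\mathcal{E}}
\def\calF{\mathcal{F}} \def\calL{\mathcal{L}} \def\calN{\mathcal{N}}
\def\calP{\mathcal{P}} \def\calV{\mathcal{V}}
\def\grg{\mathfrak{g}} \def\grP{\mathfrak{P}} \def\grq{\mathfrak{q}}
\DeclareMathOperator{\End}{End} \DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sp}{Sp} \DeclareMathOperator{\GSp}{GSp}
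\DeclareMathOperator{\GL}{GL} \DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad} \DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\disc}{disc} \DeclareMathOperator{\Fr}{Fr}

\begin{document}

\title[Hilbert irreducibility at CM points]{Hilbert irreducibility at CM points of Siegel modular varieties and superspecial reductions of CM abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Hilbert irreducibility theorem for the Weyl CM points of a Siegel modular variety of any genus $g\ge 2$. Outside finitely many Hilbert modular subvarieties, a cover disjoint from the level covers has an irreducible fiber at every such point, even over the maximal abelian extension of the Galois closure of the CM field. We also prove an open image theorem at these points for arbitrary $\ell$-adic local systems. The main step is a theorem of Linnik type for CM tori in higher rank. Applications include a converse to the main theorem of complex multiplication and a case of the Zilber--Pink conjecture.
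\end{abstract}

\maketitle

\section{Introduction}

Let $g\ge 2$ and $N\ge 3$, and let $S=S_N$ be the moduli scheme over $\Z[\zeta_N,1/N]$ of principally polarized abelian varieties of dimension $g$ with symplectic level-$N$ structure. A point $x\in S(\Qbar)$ is a \emph{Weyl CM point} if $K=\End^0(A_x)$ is a CM field of degree $2g$ whose Galois closure $\wt K$ has the largest possible group, $(\Z/2\Z)^g\rtimes\mathfrak S_g$. These are the CM points of generic type; see Chai and Oort \cite{CO}. By the theory of Shimura and Taniyama, $x$ and its lifts to all levels are defined over abelian extensions of $\wt K$. The Galois group acts on them through class groups of the CM torus
\[ T^{K,\Q}=\{t\in R_{K/\Q}\mathbb G_{\rm m}: t\bar t\in \mathbb G_{\rm m}\}, \]
whose orders were computed by Guo, Sheu and Yu \cite{GSY}.

One reason to study these class groups is to understand the Galois orbits of CM points. Lower bounds for their size led to Tsimerman's proof \cite{Ts} of the Andr\'e--Oort conjecture for $S$, and their distribution is the subject of a conjecture of S.-W. Zhang \cite{Zh}. For elliptic curves, Michel \cite{Mi} showed that a large orbit fills the supersingular locus at an inert prime. Related results for groups built from $\GL_2$, under splitting conditions at fixed primes, are in \cite{ALMW,DWY}.

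The Andr\'e--Oort conjecture concerns CM points on \emph{subvarieties} of $S$. Here we consider CM points under \emph{covers} of $S$. For roots of unity in place of CM points, the corresponding irreducibility theorem is due to Dvornicich and Zannier \cite{DZ}; see also \cite{Za}. The theorem of Hilbert and its $\ell$-adic forms, due to Serre \cite{Se} and to Cadoret and Tamagawa \cite{CT}, concern points of bounded degree, so they reach only finitely many CM points. We know of no earlier result of this kind for the CM points of $S$.

For a Weyl CM point $x$, let $K^+$ be the maximal totally real subfield of $K$, and put
\[ O_x=\End(A_x),\quad O_x^+=O_x\cap K^+,\quad \Delta(x)=|\disc O_x|,\quad \Delta^+(x)=\disc O_x^+ . \]
These orders need not be maximal. Let $k\ni\zeta_N$ be a number field and put $k_x=k\wt K$. We write $\Gamma_M=\Gal(\Qbar/M)$. Let $V\subset S_k$ be a dense open subset, and let $\pi:Y\to V$ be a finite \'etale cover with $Y$ geometrically connected over $k$. The torsion of the universal abelian variety defines a normal subgroup
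\[ C_Y:=\ker\big(\pi_1(Y_{\Qbar})\to \Sp_{2g}(\wh\Z)\big) \]
of $\pi_1(Y)$. It is the part of the geometric fundamental group on which complex multiplication imposes no visible constraint.

\begin{thm}\label{main}
Let $\pi:Y\to V$ be as above.
\begin{enumerate}
\item Suppose that $Y\times_S S_M$ is geometrically connected for every multiple $M$ of $N$. There is a constant $d_0$ such that every Weyl CM point $x$ with $\Delta^+(x)>d_0$ lies in $V$, and $\Gamma_{k_x^{\ab}}$ acts transitively on $\pi^{-1}(x)$.
\item Let $\rho:\pi_1(Y)\to\GL_a(\Q_\ell)$ be any continuous representation. There is a constant $d_0$ such that every Weyl CM point $x$ with $\Delta^+(x)>d_0$ lies in $V$, and for each $y\in\pi^{-1}(x)$ the image of $\Gamma_{k_x^{\ab}(y)}$ under the specialization of $\rho$ at $y$ contains $\rho(C_Y)$.
\end{enumerate}
\end{thm}

The points with $\Delta^+(x)\le d_0$ lie on finitely many Hilbert modular subvarieties. Such exceptions are unavoidable, because a ramified cover may split over a Hilbert modular subvariety. The assertion $x\in V$ is the known Andr\'e--Oort theorem for Weyl CM points, which our proof does not use. CM points that are not of Weyl type are not treated here.

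The theorem shows that Siegel modular functions are the only algebraic functions on $S$ with abelian values at a Zariski dense set of Weyl CM points. It also shows that a family of abelian varieties of dimension $h\neq g$ over $Y$ with full monodromy has open Galois image above all Weyl CM points with $\Delta^+(x)$ large. For instance, this applies to the Prym surfaces of CM curves of genus three.

The main step in the proof is the following higher rank analogue of Michel's surjectivity result. Fix $\Qbar\subset\C$ and let $c\in\Gamma_\Q$ be complex conjugation. A place $\grP\mid p$ of $\Qbar$ is \emph{admissible} for $x$ if $p\nmid 2N\Delta(x)$ and its Frobenius acts on $\wt K$ as $c$.

\begin{thm}\label{linnik}
There is a constant $C=C(g,N,k)$ with the following property. Let $\grP\mid p$ be admissible for a Weyl CM point $x$, and suppose that
\[ \log\Delta^+(x)\ge\big(\log p+\log\log\Delta(x)\big)^C. \]
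Then every superspecial point of $S(\overline\F_p)$ is the reduction at $\grP$ of a $\Gamma_{k_x}$-conjugate of $x$.
\end{thm}

As in Linnik's ergodic method, we move along the Galois orbit by split primes. We use many primes at several scales, arranged so that the returns of the orbit multiply independently in a finite symplectic group. The method of Bourgain and Gamburd \cite{BG} then applies. For Theorem~\ref{main} we construct one CM point with a large fiber and pass this property to all the others through their common superspecial reductions. The idea of detecting Galois theoretic properties of CM points by supersingular reduction comes from the work of Cornut and Vatsal on Heegner points; see \cite{Co}.

The only recent result we need is the following zero-free half-plane, which supplies the small primes. It is the main theorem of the preprint \cite{Liu} of B.~Liu, which builds on \cite{OAI} and on work of Cureton and Thorner:
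\begin{equation}\label{qrh}
\text{no finite order Hecke $L$-function of a number field vanishes for $\operatorname{Re}(s)>7/8$.}
\end{equation}
Any constant less than $1$ would serve in place of $7/8$.

Section~\ref{sec:R} collects facts on CM points, their reductions and small primes. Theorem~\ref{linnik} is proved in Section~\ref{sec:L} and Theorem~\ref{main} in Section~\ref{sec:P}. Section~\ref{sec:E} contains the applications.

\section{CM tori and reductions of CM points}\label{sec:R}

Enlarging $k$ only strengthens our theorems, so we assume that $k$ is Galois over $\Q$. Implied constants may depend on $g$, $N$, $k$ and other fixed data, but never on the CM points or on $p$. We use Jordan's theorem repeatedly: a subgroup of a finite group that meets every conjugacy class is the whole group.

\subsection{The reciprocity law}
Let $x$ be a Weyl CM point of type $(K,\Phi)$. Put $T=T^{K,\Q}$ and let $T^1\subset T$ be the norm one torus. Let $\wh TA_x$ be the adelic Tate module. For $t\in T(\A_f)$ with $t\bar t\in\Q_{>0}\cdot(\wh\Z^\times\cap(1+N\wh\Z))$, the lattice $t\,\wh TA_x$ defines a point $t\cdot x\in S(\Qbar)$. With the appropriate sign of the Artin map, the main theorem of complex multiplication \cite{De} says that if $\sigma\in\Gamma_{k_x}$ corresponds to the finite idele $z$ of $k_x$, then
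\[ \sigma x=r_\Phi(z)\cdot x,\qquad r_\Phi(z)=\prod_{\varphi\in\Phi}\varphi^{-1}N_{k_x/\varphi K}(z). \]
Let $\calN_x$ be the stabilizer of $x$ in $\Gamma_{k_x}$. Then $G_x:=\Gamma_{k_x}/\calN_x$ is a finite abelian group. We write $G_x^m$ for its subgroup of $m$th powers.

\begin{lemma}\label{rec}\
\begin{enumerate}
\item The element $c$ normalizes $\calN_x$, and $\gamma^2\in\calN_x$ for every $\gamma\in c\,\Gamma_{k_x}$.
\item If $\ell$ splits completely in $k_x$, then every element of $T(\Q_\ell)\subset(\Q_\ell^\times)^{2g}$ whose components are powers of $\ell$ lies in the image of $r_\Phi$.
\item The field $k_x(x)$ is unramified outside $N\Delta(x)d_k$. Its degree, and the Weil height of $x$ in a fixed quasi-projective embedding of $S$, are at most $\Delta(x)^{O(1)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) We have $r_\Phi(z)r_\Phi(cz)=N_{k_x/\Q}(z)$. Since $\zeta_N\in k$, this scalar is a positive rational number times a unit congruent to $1$ modulo $N$, so it fixes $x$. Thus $c\sigma c$ acts on $x$ as $\sigma^{-1}$, which gives both claims.

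(2) All $2^g$ CM types of $K$ are conjugate to $\Phi$, and they generate the cocharacter group of $T$. Apply $r_\Phi$ to the ideles equal to $\ell$ at one prime above $\ell$ and to $1$ elsewhere.

(3) The group $G_x$ embeds in $T(\Q)\backslash T(\A_f)/U_x$, where $U_x$ consists of the elements of $T(\A_f)\cap\wh O_x^\times$ congruent to $1$ modulo $N$. This gives the ramification, and the degree bound follows from \cite[Theorem 1.1 and Lemma 6.1]{GSY}. The variety $A_x$ has an isogeny of degree $\Delta(x)^{O(1)}$ to one with CM by $O_K$. Its Faltings height is therefore at most $\Delta(x)^{O(1)}$ by \cite[Corollary 3.3]{Ts}. The comparison of heights \cite{Pa} finishes the proof.
\end{proof}

\subsection{Superspecial reduction}
Let $\grP\mid p$ be admissible for $x$, and denote reduction at $\grP$ by a bar. We have $O_x\otimes\Z_p=(\Z_{p^2})^g$. So $\bar A_x[p^\infty]$ is a product of $g$ supersingular groups of height two, and $\bar A_x$ is superspecial.

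Let $E$ be $\Q$ or $K^+$, and put $n=g/[E:\Q]$. Let $D_E$ be the centralizer of $E$ in $\End^0(\bar A_x)$, with Rosati involution $\dagger$, and put $R_E=D_E\cap\End(\bar A_x)$. Then $R_E\cap K=O_x$. The $\Q$-group
\[ I_E=\{\gamma\in D_E:\gamma\gamma^\dagger=1\}\supset T^1 \]
is the restriction of scalars of a form of $\Sp_{2n}$ over $E$, and $I_E(\R)$ is compact. Let $U_E\subset I_E(\A_f)\cap\wh R_E$ be the subgroup acting trivially on $\bar A_x[N]$, and put
\[ X_E=I_E(\Q)\backslash I_E(\A_f)/U_E . \]
Since $N\ge3$, the group $I_E(\Q)$ meets each conjugate of $U_E$ trivially. Modifying all the $\ell$-divisible groups of $\bar A_x$ by an element of $I_E(\A_f)$ gives a map $X_E\to S(\overline\F_p)$; see \cite[Theorem 2.2]{Yu}. It sends $t\in T^1(\A_f)$ to the reduction of $t\cdot x$. We put
\[ (\Delta_E,\Delta_E')=\begin{cases}(1,\Delta^+(x)) & \text{if $E=\Q$;}\\ (\Delta^+(x),\Delta(x)) &\text{if $E=K^+$.}\end{cases} \]
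We give $D_E$ the Euclidean norm $|a|^2=\operatorname{tr}(aa^\dagger)$, the trace being taken on a Tate module. Nonzero elements of any $\dagger$-stable order have length at least $1$.

\begin{lemma}\label{red}\
\begin{enumerate}
\item The covolume of $R_E$ and the cardinality of $X_E$ are at most $(p\Delta_E)^{O(1)}$.
\item Every superspecial point of $S(\overline\F_p)$ lies in the image of $X_\Q$.
\item Let $x'$ be a Weyl CM point for which $\grP$ is admissible, with $O_{x'}^+\simeq O_x^+$. Suppose that there is an $O_x^+$-linear isomorphism $\wh TA_x\simeq\wh TA_{x'}$ preserving Weil pairings and level structures. Then $\bar x'$ lies in the image of $X_{K^+}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The order $R_\Q$ is maximal in an algebra ramified only at $p$ and $\infty$, and the mass formula \cite{Yu} bounds $|X_\Q|$. Choose a generator $\alpha\in O_x^+$ of $K^+$ of length $\Delta^+(x)^{O(1)}$. Then $R_{K^+}$ is the kernel of $\ad\alpha$ on $R_\Q$, which bounds its covolume. A point of $X_{K^+}$ is determined by its image in $X_\Q$ and an element of length $|\alpha|$ in the corresponding order. There are $|\alpha|^{O(1)}$ such elements.

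(2), (3) Totally positive Hermitian forms over a totally definite quaternion algebra are classified by their rank. Together with the Skolem--Noether theorem, this gives an $E$-linear quasi-isogeny between the two reductions that preserves the polarizations. It remains to see that their $\ell$-divisible groups, with all structures, are isomorphic for every $\ell$. For $\ell\ne p$ this is clear in (2) and assumed in (3). For $\ell=p$, a superspecial $p$-divisible group has a unique principal quasi-polarization up to isomorphism \cite[Proposition 6.1]{LiO}. In (3) we apply this to each of the $g$ factors cut out by $O_x^+\otimes\Z_p=\Z_p^g$.
\end{proof}

\subsection{Small primes}

\begin{lemma}\label{cheb}
There is an absolute constant $\kappa$ with the following property. Let $\gamma$ be an automorphism of a number field $M$, and let $y\ge(2+\log|d_M|)^\kappa$. Then at least $y^{4/5}$ primes in $[y^{1/2},y]$ are unramified in $M$ and lie below a place of $\Qbar$ whose Frobenius restricts to $\gamma$ on $M$.
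\end{lemma}
\begin{proof}
The extension $M/M^\gamma$ is cyclic, and $[M:\Q]\ll 1+\log|d_M|$. By \eqref{qrh} and the explicit formula of \cite{LO}, the sum of $\log N\mathfrak p$ over the primes $\mathfrak p$ of $M^\gamma$ with Frobenius $\gamma$ and norm at most $y$ is
\[ y/[M:M^\gamma]+O\big(y^{7/8}(\log y)^2(1+\log|d_M|)\big). \]
Discard the primes of degree greater than one, those dividing $d_M$ and those of norm less than $y^{1/2}$. At most $[M:\Q]$ of the others lie above any one rational prime.
\end{proof}

\section{Proof of Theorem~\ref{linnik}}\label{sec:L}

We prove the following statement. By Lemma~\ref{red} (2), its case $E=\Q$ gives Theorem~\ref{linnik}.

\begin{thm}\label{surj}
Fix $m\ge1$. There are constants $C$ and $s_0$ with the following property. Let $\grP\mid p$ be admissible for a Weyl CM point $x$, and let $E\in\{\Q,K^+\}$. Suppose that a real number $s\ge s_0$ satisfies
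\[ s\ge\log\big(p\,\Delta_E\log\Delta(x)\big)\quad\text{and}\quad \log\Delta_E'\ge s^C. \]
Then every point in the image of $X_E$ is the reduction of $\sigma x$ for some $\sigma\in G_x^m$.
\end{thm}

\subsection{Products in finite symplectic groups}
The next two lemmas are standard consequences of \cite{No} and of \cite{BG,BGT,PS}.

\begin{lemma}\label{gen}
There is an integer $e_0=e_0(n)\geq 1$ such that the following holds for all large primes $q$. If $G\subset\Sp_{2n}(\F_q)$ is a subgroup that acts absolutely irreducibly on the Lie algebra and contains an element $\delta$ with $\delta^{e_0}\ne1$, then $G=\Sp_{2n}(\F_q)$.
\end{lemma}
\begin{proof}
Suppose that $q$ divides $|G|$. The one-parameter groups through the elements of order $q$ generate a nontrivial connected algebraic group normalized by $G$. By irreducibility it is $\Sp_{2n}$, and \cite[Theorem B]{No} gives $G=\Sp_{2n}(\F_q)$.

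Otherwise $G$ lifts to characteristic zero, so it has an abelian normal subgroup $G_0$ of bounded index. This subgroup lies in a maximal torus of $\Sp_{2n}$ over $\overline\F_q$. Its fixed space in the Lie algebra is nonzero and $G$-stable, so $G_0$ is central. Hence $|G|$ is bounded, which is excluded by a suitable $e_0$.
\end{proof}

A probability measure on $\Sp_{2n}(\Z/q^{2m}\Z)$ is called \emph{$\eta$-spread} if its reduction modulo $q$ gives mass at most $q^{-\eta}$ to every coset of every proper subgroup of $\Sp_{2n}(\F_q)$.

\begin{lemma}\label{prod}
There is an integer $\nu=\nu(n,m,\eta)$ such that, for all large primes $q$, every convolution of $\nu$ measures that are $\eta$-spread has full support in $G=\Sp_{2n}(\Z/q^{2m}\Z)$.
\end{lemma}
\begin{proof}
We first show that if a symmetric set $B\ni 1$ surjects onto $\Sp_{2n}(\F_q)$, then $B^{O(1)}=G$. The extension $\Sp_{2n}(\Z/q^2\Z)\to\Sp_{2n}(\F_q)$ does not split, because every lift of a transvection has order $q^2$. So $B^3$ contains an element $1+qZ$ with $Z\not\equiv0 \pmod q$. Choose a long root vector $w\in\mathfrak{sp}_{2n}(\F_q)$ with $[w,[w,Z]]=\theta w\neq0$. Then
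\[ (\Ad\exp(aw)-1)(\Ad\exp(w)-1)Z=a\theta w\qquad(a\in\F_q). \]
The conjugates of $w$ span the Lie algebra, so $B^{O(1)}$ surjects modulo $q^2$. As the Lie algebra is perfect, boundedly many commutators fill each further layer.

Let $\mu$ be symmetric and $\eta$-spread, and let $\epsilon>0$ be small. Suppose that $\|\mu*\mu\|_2>q^{-\epsilon}\|\mu\|_2$. By the weighted Balog--Szemer\'edi--Gowers lemma \cite[Lemma 1.4.1]{Tao}, there is a $q^{O(\epsilon)}$-approximate subgroup $B$ with $|B|\le q^{O(\epsilon)}\|\mu\|_2^{-2}$, a translate of which has mass at least $q^{-O(\epsilon)}$. Its reduction generates $\Sp_{2n}(\F_q)$ and has at least $q^{\eta/2}$ elements. By the product theorem \cite{BGT,PS} this reduction has density at least $q^{-O(\epsilon)}$. Nontrivial representations of $G$ have dimension at least $(q-1)/2$, so $B^3$ surjects onto $\Sp_{2n}(\F_q)$ by Gowers' argument \cite[\S1.3]{Tao}. The first paragraph now gives $|B|\ge q^{-O(\epsilon)}|G|$, and hence $\|\mu\|_2^2\le q^{1/2}/|G|$.

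For any $\eta$-spread $\mu$, apply this to $\check\mu*\mu$ and its successive convolution squares, which are all $\eta$-spread. After boundedly many steps the last inequality holds. By the bound on dimensions, that convolution power has norm $O(q^{-1/4})$ on functions of mean zero. Thus $\mu$ itself has norm at most $q^{-\epsilon'}$ there, with $\epsilon'=\epsilon'(n,m,\eta)>0$. Take $\nu$ with $q^{-\nu\epsilon'}<1/|G|$.
\end{proof}

\subsection{Small endomorphisms of the Lie algebra}
Put $n_1=(2g^2+g)^2$ and $\eta=1/(4n_1+4)$. Take $\nu$ from Lemma~\ref{prod}, valid for $n=1$ and $n=g$, and put $C=\nu+4$. We assume the hypotheses of Theorem~\ref{surj} with $s_0$ large, and drop the subscript $E$ from $D,R,I,U,X$.

Put $P=e^{C_0s}$. Let $\calP$ be the set of primes in $[P^{1/2},P]$ that split completely in $k_x$ and do not divide $Np\Delta(x)$. By Lemmas~\ref{red} and \ref{cheb}, we can choose the constant $C_0$ so that
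\[ |\calP|\ge P^{3/4},\qquad |X|,\ \operatorname{covol}(R),\ \Delta_E,\ \log\Delta(x)\le P^{1/10}. \]
For each $\ell\in\calP$ choose a prime of $K$ above $\ell$. Let $t_\ell\in T^1(\Q_\ell)$ have component $\ell^m$ at this prime, $\ell^{-m}$ at its conjugate and $1$ elsewhere. Let $H\subset T^1(\A_f)$ be the group generated by the $t_\ell$. By Lemma~\ref{rec} (2) we have $H\cdot x\subset G_x^mx$. \emph{It therefore suffices to prove that $H\to X$ is surjective.}

For $q\in\calP$, let $\grq$ be the prime of $E$ below the chosen prime of $K$. The component $U_\grq$ of $U$ is isomorphic to $\Sp_{2n}(\Z_q)$.

Let $\grg=\{w\in D:w^\dagger=-w\}$ be the Lie algebra of $I$. For $y\in H$ put $R_y=D\cap y\wh Ry^{-1}$ and $\grg_y=\grg\cap R_y$. The order $R_y$ meets $K$ in $O_x$ and has the same covolume as $R$. By Minkowski's theorem it has a basis of vectors of length $P^{O(1)}$, so sizes of coordinates and Euclidean lengths agree up to factors $P^{O(1)}$. We use Cramer's rule in the following form: a linear system of bounded size with integer coefficients at most $B$ has a basis of integer solutions of size $B^{O(1)}$.

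For $B\ge P$, let $\calV_y(B)$ be the set of $v\in\End_E(\grg)\smallsetminus E$ that preserve $\grg_y$ and have norm at most $B$. It has $B^{O(1)}$ elements. We call $\ell\in\calP$ \emph{bad} for $v$ if $\Ad(t_\ell)^{-1}v\Ad(t_\ell)$ preserves $\grg_y\otimes\Z_\ell$.

\begin{lemma}\label{bad}
If $\log B\le s^{C-1}$ and $v\in\calV_y(B)$, then at most $P^{-1/2}|\calP|$ primes are bad for $v$.
\end{lemma}
\begin{proof}
We first show that $v$ does not commute with $T^1$. Otherwise $\mathfrak l=\{w\in\grg:[\ad w,v]=0\}$ is a proper $E$-subalgebra containing $\operatorname{Lie}T^1$.

Suppose that $E=\Q$. The Galois group permutes the long roots transitively and the short roots transitively, and the short root spaces generate $\grg\otimes\Qbar$. So $\mathfrak l$ contains no short root space. Its centralizer in $D$ then lies between $K^+$ and $K$, and $K^+$ is the set of symmetric elements commuting with $\mathfrak l$. If $E=K^+$, then $\grg$ consists of the pure quaternions of a division algebra. In this case $\mathfrak l=\operatorname{Lie}T^1$, and its centralizer is $K$. By Cramer's rule, $O_x^+$ in the first case and $O_x$ in the second has a sublattice of finite index spanned by vectors of length $B^{O(1)}$. Hence $\log\Delta_E'\ll s^{C-1}$, contrary to the hypothesis.

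Write $v=\sum v_\chi$ over $\wt K$, where $\chi$ runs over the weights of $T^1$ in $\End_\Q(\grg)$. Choose $w\in O_x\cap\grg$ of length $\Delta(x)^{O(1)}$ that separates these weights. The weight projectors are polynomials in $[\ad w,\cdot\,]$, with a common denominator $b\le\Delta(x)^{O(1)}$. So the matrix entries of $bv_\chi$ on $\grg_y$ are algebraic integers, all of whose conjugates are at most $(\Delta(x)B)^{O(1)}\le \Delta(x)^{O(1)}$.

Fix $\chi\ne0$ with $v_\chi\ne0$, and a nonzero entry $\beta$ of $bv_\chi$. Let $\ell\nmid b$ be bad. The Galois group acts on the characters of $T^1$ by all signed permutations, so there is an embedding $\wt K\to\Q_\ell$ for which $\chi(t_\ell)$ is divisible by $\ell$. The $\chi$-component of $\Ad(t_\ell)^{-1}v\Ad(t_\ell)$ is $\chi(t_\ell)^{-1}v_\chi$, and it is $\ell$-integral. Thus $\ell$ divides the norm of $\beta$. There are therefore $O(\log\Delta(x))$ bad primes.
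\end{proof}

\subsection{Returns at one scale}
Let $\bar H$ be the image of $H$ in the finite group $T^1(\Q)\backslash T^1(\A_f)/(T^1(\A_f)\cap U)$. All properties of $y\in H$ considered in this subsection depend only on its class in $\bar H$, and proportions refer to $\bar H$.

\begin{prop}\label{scale}
Let $U'\subset U$ be an open subgroup containing $T^1(\A_f)\cap U$. Put $X'=I(\Q)\backslash I(\A_f)/U'$ and $r=\lceil\log(P^2|X'|)\rceil$, and suppose that $r\le s^{\nu+1}$. There is a set $\calL\subset\calP$ of $O(r)$ primes such that all $y\in H$ outside a proportion $5/P$ admit a nonempty finite family of relations
\[ yh_a\in I(\Q)\,y\,u_a\qquad(a\in\calA,\ h_a\in H,\ u_a\in U') \]
with the following properties.
\begin{enumerate}
\item Each $h_a$ is a product of elements $t_\ell^{\pm1}$ with distinct $\ell\in\calL$.
\item For all but $P^{-1/4}|\calP|$ primes $q\in\calP\smallsetminus\calL$, the distribution of $(u_a)_\grq \bmod q^{2m}$, for $a$ uniform in $\calA$, is $\eta$-spread.
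\end{enumerate}
\end{prop}
\begin{proof}
Let $J$ be a constant to be chosen, and take distinct primes $\ell_{ij}\in\calP$ for $1\le i\le r$ and $1\le j\le J$. They form the set $\calL$. For $a\in\{1,\dots,J\}^r$ put $t_a=\prod_it_{\ell_{i,a_i}}$. Given $z\in H$, partition the indices $a$ into \emph{cells} according to the image of $zt_a$ in $X'$. For $a$ and $b$ in the same cell there are unique elements $\delta_{ab}\in I(\Q)$ and $u_{ab}\in U'$ with
\begin{equation}\label{ret}
zt_a=\delta_{ab}\,zt_b\,u_{ab}.
\end{equation}
Uniqueness gives $\delta_{aa'}=\delta_{ab}\delta_{a'b}^{-1}$. The element $\delta_{ab}$ is unitary, and its denominator with respect to $R_z$ is at most $P^{2mr}$. By Cramer's rule there is a constant $C_1$ such that the commutant in $\End_E(\grg)$ of at most $n_1$ elements $\Ad\delta_{ab}$ is either $E$ or meets $\calV_z:=\calV_z(P^{C_1r})$. We have $|\calV_z|\le P^{C_2r}$ for a constant $C_2\ge1$. Neither constant depends on $J$, and we take $J=\lceil e(1+4C_2)\rceil$.

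\emph{Choice of the primes.} Call $z$ \emph{good} if every $v\in\calV_z$ has fewer than $4C_2r$ bad primes among the $\ell_{ij}$. Choose the $\ell_{ij}$ independently and uniformly in $\calP$. They are distinct with probability greater than $1/2$. By Lemma~\ref{bad}, a given $z$ fails to be good with probability at most
\[ P^{C_2r}\cdot2^{rJ}\cdot P^{-2C_2r}\le 1/P. \]
So we can fix distinct primes for which all $z$ outside a proportion $4/P$ are good.

For uniform $z$ and $b$, the element $y=zt_b$ is uniform. The probability that the cell of $b$ has density less than $1/(P|X'|)$ is at most $1/P$. Hence every $y$ outside a proportion $5/P$ can be written as $zt_b$, where $z$ is good and the cell $\calA$ of $b$ has density at least $Pe^{-r}$. For such $y$ put $h_a=t_at_b^{-1}$ and $u_a=u_{ab}$. This gives the relations and (1).

\emph{Irreducibility over $E$.} Fix $a'\in\calA$ and $v\in\calV_z$, and suppose that $\Ad\delta_{aa'}$ commutes with $v$. If $a_i\ne a_i'$ and $\ell=\ell_{i,a_i}$, then \eqref{ret} shows that $\Ad(t_\ell^{-1}\delta_{aa'})$ is an automorphism of $\grg_z\otimes\Z_\ell$. Thus $\ell$ is bad for $v$. Let $b_i$ be the number of bad primes among $\ell_{i1},\dots,\ell_{iJ}$. The set of such $a$ has density at most
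\[ \prod_{i=1}^r\frac{1+b_i}{J}\le\Big(\frac{1+4C_2}{J}\Big)^r\le e^{-r}, \]
so its relative density in $\calA$ is at most $1/P$.

Now choose $a^0,\dots,a^{n_1}$ independently and uniformly in $\calA$, and put $\delta_i=\delta_{a^ia^0}$. As long as the commutant of $\Ad\delta_1,\dots,\Ad\delta_{i-1}$ is larger than $E$, it becomes smaller at the next step with probability at least $1-1/P$. With probability at least $1-n_1/P$, the commutant of all the $\Ad\delta_i$ is therefore $E$. These elements preserve a definite form, so they act semisimply. In that event, words of bounded length in them span $\End_E(\grg)$ over $E$. Moreover some $\delta_i$ is not $1$, and it has infinite order because it is congruent to $1$ modulo $N$.

\emph{Reduction modulo $\grq$.} In the same event, clear the denominators of these words and multiply them by a reduced basis of $E\cap O_x$. They then span a sublattice of index $P^{O(r)}$ in $\End_E(\grg)\cap\End(\grg_z)$. The nonzero element $\delta_i^{e_0}-1$ also has height $P^{O(r)}$. By Lemma~\ref{gen}, the $\delta_i$ generate $\Sp_{2n}(\F_q)$ modulo $\grq$ for all but $O(r\log P)$ primes $q\in\calP\smallsetminus\calL$.

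So a random pair consisting of a tuple $(a^i)$ and a prime $q$ fails to generate with probability at most $P^{-1/2}$. For all but $P^{-1/4}|\calP|$ primes $q$, a random tuple fails with probability at most $P^{-1/4}$. Take such a $q$, and suppose that a proportion $\theta$ of the $\delta_{ab}$ lie in one right coset of a proper subgroup modulo $\grq$. Then all the $\delta_i$ lie in that subgroup with probability at least $\theta^{n_1+1}$. Hence $\theta\le P^{-\eta}\le q^{-\eta}$. By \eqref{ret} we have $(u_a)_q=z_q^{-1}\delta_{ab}^{-1}z_q$, and (2) follows.
\end{proof}

\subsection{Proof of Theorem~\ref{surj}}
We apply Proposition~\ref{scale} to subgroups $U_1,\dots,U_\nu$ in turn, obtaining integers $r_j$ and sets $\calL_j$. Take $U_1=U$. Let $U_{j+1}$ be the intersection of the groups $hUh^{-1}$ for
\[ h=\prod_{\ell\in\calL_1\cup\dots\cup\calL_j}t_\ell^{e_\ell},\qquad|e_\ell|\le\nu. \]
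It contains $T^1(\A_f)\cap U$, and its index in $U$ is $P^{O(r_j)}$. Thus $r_1\ll s$ and $r_{j+1}\ll sr_j$, so the condition $r_j\le s^{\nu+1}$ holds throughout.

Choose $y\in H$ that satisfies the conclusion of the proposition at all $\nu$ scales. Then choose $q\notin\bigcup\calL_j$ that satisfies (2) at all scales. Take one relation $yh_j\in I(\Q)yu_j$ from each scale. With $h'=h_{j-1}\cdots h_1$ we have
\[ I(\Q)\,yh_jh'=I(\Q)\,yh'\cdot(h'^{-1}u_jh'). \]
The last factor lies in $U$ by the choice of $U_j$, and it has the same $q$-component as $u_j$. By induction,
\[ I(\Q)\,yh_\nu\cdots h_1=I(\Q)\,yu,\qquad u\in U,\quad u_\grq=(u_1)_\grq\cdots(u_\nu)_\grq. \]
By Lemma~\ref{prod}, every class modulo $q^{2m}$ occurs as $u_\grq$. The coset $ut_qU$ depends only on this class. Multiplying on the right by $t_q$, we conclude that the image of $H$ in $X$ contains the image of $yUt_qU$.

Consider the averaging operator on $X$ attached to $Ut_qU$. By strong approximation, the only functions in $L^2(I(\Q)\backslash I(\A_f))$ invariant under $\Sp_{2n}(E_\grq)$ are the constants. So this operator has norm $O(q^{-1/2})$ on functions of mean zero, with a constant depending only on $g$ and $m$. For $n\ge2$ this follows from Oh's bound on matrix coefficients \cite[Theorem 1.1]{Oh}. For $n=1$ it follows from the Jacquet--Langlands correspondence and the bound $q^{1/4}$ of \cite{GJ} for Satake parameters.

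The Haar measure on $X$ is uniform, and $q^{-1/2}\le P^{-1/4}$ while $|X|\le P^{1/10}$. The norm is therefore less than $1/|X|$, so every matrix entry of the operator is positive. Thus $yUt_qU$ surjects onto $X$, and so does $H$. \qed

\section{Proof of Theorem~\ref{main}}\label{sec:P}

Until Section~\ref{sec:end} we fix a finite group $Q$ and a homomorphism $\rho:\pi_1(V)\to Q$ with $\rho(C_V)=Q$. Let $W\to V$ be the corresponding $Q$-torsor. For a Weyl CM point $x\in V$, the fiber gives a homomorphism $\rho_x:\calN_x\to Q$, defined up to conjugation. Put $h^\sigma=\sigma^{-1}h\sigma$. For $\sigma\in\Gamma_{k_x}$, the elements $\rho_{\sigma x}(h)$ and $\rho_x(h^\sigma)$ are conjugate.

\subsection{Full points}

\begin{defn}
A Weyl CM point $x$ is \emph{$m$-full} if $x\in V$ and there is an element $h\in\calN_x$ such that the elements $\rho_{\sigma x}(h)$, for $\sigma\in G_x^m$, meet every conjugacy class of $Q$.
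\end{defn}

\begin{lemma}\label{full}
If $x$ is $m$-full, then $\rho_x(\Gamma_{k_x^{\ab}})=Q$.
\end{lemma}
\begin{proof}
By Jordan's theorem $\rho_x$ is surjective, so $Q_1=\rho_x(\Gamma_{k_x^{\ab}})$ is normal in $Q$. The elements $h^\sigma$ are congruent modulo commutators of $\Gamma_{k_x}$, so they have the same image in $Q/Q_1$. This group thus has only one conjugacy class.
\end{proof}

\begin{prop}\label{base}
For every $m\ge1$ there is an $m$-full Weyl CM point.
\end{prop}
\begin{proof}
Let $\calF$ be the union of the function fields of the complex varieties $S_M$. The cover $W$ gives a Galois extension $\calE/\calF$ with group $Q$. The map $\tau\mapsto d\tau$ of the Siegel upper half space induces an automorphism of $\calF$, which transports $\calE$ to an extension $\calE^{(d)}$. We claim that for any finite Galois extension $\calE'/\calF$ we have $\calE^{(\ell^m)}\cap\calE'=\calF$ for all large primes $\ell$. (Compare \cite[\S4]{CDT} for modular curves.)

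Choose $M$ such that $\calE$ and $\calE'$ descend to Galois covers of $S_M$ with the same groups, and let $\ell\nmid M$. Pull back the branch locus of the intersection to the upper half space. Since the level covers are \'etale, this closed set does not depend on the level. It is stable under the principal congruence subgroup $\Gamma(M)$ and under its conjugate by $\tau\mapsto\ell^m\tau$. The group these generate is unbounded in $\Sp_{2g}(\Q_\ell)$. So it contains $\Gamma(M)$ with infinite index, and it is dense in $\Sp_{2g}(\R)$. The branch locus is therefore empty, and the congruence subgroup property \cite{BMS} proves the claim.

We can thus choose large distinct primes $\ell_1,\dots,\ell_{|Q|}$, split completely in $k$, such that the fields $\calE^{(d_j)}$ with $d_j=\ell_j^m$ are linearly disjoint over $\calF$. Put $L=\prod d_j$. Let $Z\to S$ classify Lagrangian subgroups $\calC\simeq(\Z/L\Z)^g$ of $A[L]$, and define $f_j:Z\to S$ by $f_j(A,\calC)=A/\calC[d_j]$. As $d_j\equiv1\pmod N$, this map is induced by $\tau\mapsto d_j\tau$. Let $L'$ be a product of further large primes, one for each conjugacy class of $(\Z/2\Z)^g\rtimes\mathfrak S_g$.

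Over $\bigcap f_j^{-1}(V)$, the fiber product of the covers $f_j^*W$ and $S_{NLL'}\to Z$ is a geometrically connected Galois cover. Its group is
\[ Q^{|Q|}\times\mathbf P(\Z/L\Z)\times\Sp_{2g}(\Z/L'\Z), \]
where $\mathbf P$ is the Siegel parabolic subgroup. The same holds modulo a prime above a large $q$ that splits completely in $k(\zeta_{LL'})$. The ordinary locus is dense there. The geometric monodromy of $A[q]^{\text{\'et}}$ on the ordinary locus of $S$ is $\GL_g(\F_q)$ \cite[V.7]{FC}. Our cover has degree independent of $q$, so on it this monodromy still contains $\SL_g(\F_q)$.

By Chebotarev's theorem over finite fields, there is an ordinary point $(A_0,\calC_0)$ over some $\F_{q^f}$ whose Frobenius has the following components:
\begin{itemize}
\item[(a)] in $Q^{|Q|}$, a tuple meeting every conjugacy class of $Q$;
\item[(b)] in $\mathbf P(\Z/L\Z)$, a diagonal matrix whose entries are distinct modulo each $\ell_j$;
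\item[(c)] at the primes dividing $L'$, elements with distinct eigenvalues in maximal tori of all the possible types;
\item[(d)] in $\GL_g(\F_q)$, an element with distinct eigenvalues in $\F_q$.
\end{itemize}
By (c) and Jordan's theorem, the Weil polynomial of $A_0$ has Galois group $(\Z/2\Z)^g\rtimes\mathfrak S_g$, as in \cite{Ch}. The Serre--Tate canonical lift over $\Z_{q^f}$ is therefore a Weyl CM point $x$, with a subgroup $\calC$. By (d) we have $\wt K\subset\Q_q$, so a Frobenius element $h$ of $\Q_{q^f}$ lies in $\calN_x$.

By (b), $\ell_j$ splits completely in $k_x$, and $\calC[d_j]$ is a sum of $g$ eigenlines for $O_x$, one from each conjugate pair. Hence $f_j(x,\calC)=t_j^m\cdot x$, where $t_j\in T(\Q_{\ell_j})$ has components $1$ and $\ell_j^{-1}$. By Lemma~\ref{rec} (2) this point lies in $G_x^mx$. Now (a) says that $x$ is $m$-full.
\end{proof}

\subsection{Frobenius elements at admissible places}
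The element $h$ in the definition need not come from an admissible place. The next lemma replaces it by one that does.

\begin{lemma}\label{square}
There is an integer $m=m(g,Q)$ with the following property. Let $x'$ be $m$-full and let $x$ be any Weyl CM point. Then there is an element $\gamma\in\Gamma_\Q$, equal to $c$ on $k_xk_{x'}$, such that the elements $\rho_{\sigma x'}(\gamma^2)$, for $\sigma\in G_{x'}^2$, meet every conjugacy class of $Q$.
\end{lemma}
\begin{proof}
Write $\calN=\calN_{x'}$ and $G=G_{x'}$. We identify finite quotients of $\calN$ with their kernels, so that $G$ acts on them. A quotient is \emph{$e$-free} if none of its simple quotients is fixed by $G^e$.

\emph{Claim.} Given $e$ and $b$, there is a multiple $e'=e'(e,b)$ of $e$ as follows. Let $F$ and $F'$ be quotients of order at most $b$, where $F$ is $e'$-free. Then there is $\sigma\in G^e$ such that $\calN\to F^\sigma\times F'$ is surjective, and such that this product is $e$-free if $F'$ is.

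By Goursat's lemma the map is surjective unless $F^\sigma$ and $F'$ share a simple quotient. A simple quotient of the product that comes from neither factor is given by a character $\chi^\sigma+\chi'$ with values in some $\F_\lambda$, where $\chi$ and $\chi'$ are nonzero characters of $F$ and $F'$. If $G^e$ fixes its kernel, then $G^{e(\lambda-1)}$ fixes the character. So the unsuitable $\sigma$ lie in at most $b'=b'(b)$ cosets of subgroups of two kinds: the stabilizer of a simple quotient of $F$, or
\[ \{\sigma\in G:\chi^\sigma-\chi\text{ is fixed by }G^{e(\lambda-1)}\}. \]
If these cosets cover $G^e$, one of the subgroups meets $G^e$ with index at most $b'$. It then contains $G^{e''}$, where $e''=e\cdot b!\cdot b'!$. In the second case $(\sigma-1)^2\chi=0$ for $\sigma\in G^{e''}$, so $\sigma^\lambda$ fixes $\chi$. Both cases contradict the $e'$-freeness of $F$ for $e'=e''\cdot b!$. This proves the claim.

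Put $e_1=2^gg!$ and $b=e_1|Q|^{|Q|}$. Put $e_2=e'(e_1,b)$, $e_3=e'(e_2,b)$ and $m=e_3\cdot|Q|!$. The quotient $\rho_{x'}$ is $e_3$-free. Indeed, if $G^{e_3}$ fixed one of its simple quotients, then $G^m$ would act on that quotient by inner automorphisms, contrary to $m$-fullness. Applying the claim repeatedly, we find $\sigma_1,\dots,\sigma_{|Q|}\in\Gamma_{k_{x'}}$ with images in $G^{e_2}$ such that
\[ \Theta:\calN\to Q^{|Q|},\qquad h\mapsto(\rho_{x'}(h^{\sigma_j}))_j \]
is surjective and $e_2$-free.

The subgroup $\Gamma'=\Gamma_{k_xk_{x'}}$ is normal in $\Gamma_\Q$, and its index in $\Gamma_{k_{x'}}$ divides $e_1$. So its image in $G$ contains $G^{e_1}$. Let $\calN'=\{h\in\calN\cap\Gamma':\Theta(h^c)=1\}$. By Lemma~\ref{rec} (1) this is a normal subgroup of $\calN$ of index at most $b$. By the claim there is $\tau\in\Gamma'$, with image in $G^{e_1}$, such that $h\mapsto\Theta(h^\tau)$ maps $\calN'$ onto $Q^{|Q|}$.

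Put $\gamma_0=\tau c$ and $\gamma=\gamma_0h$ with $h\in\calN'$. Then $\gamma_0^2\in\calN$ and $\gamma^2=(\gamma_0h\gamma_0^{-1})\gamma_0^2h$. Since $(\gamma_0h\gamma_0^{-1})^\tau=h^c$, we get
\[ \Theta((\gamma^2)^\tau)=\Theta((\gamma_0^2)^\tau)\,\Theta(h^\tau). \]
Choose $h$ so that this tuple lists the elements of $Q$. Its $j$th entry is conjugate to $\rho_{\tau\sigma_jx'}(\gamma^2)$, and $\tau\sigma_j$ has image in $G^2$.
\end{proof}

From now on $m$ is the integer of Lemma~\ref{square}.

\begin{prop}\label{transfer}
Let $x'$ be $m$-full and let $x$ be any Weyl CM point. There are elements $\sigma_1,\dots,\sigma_{|Q|}\in G_{x'}^2$ and a place $\grP\mid p$, admissible for $x$ and $x'$, with
\[ p\le\big(\Delta(x')\log\Delta(x)\big)^{O(1)}, \]
such that the following holds. If each $\sigma_jx'$ has the same reduction at $\grP$ as a point of $G_x^mx$, then $x$ is $m$-full.
\end{prop}
\begin{proof}
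Extend $W\to V$ to an \'etale $Q$-torsor over an open subscheme $\mathfrak V$ of $S\otimes O_k[1/n_0]$, for a fixed integer $n_0$. Take $\gamma$ from Lemma~\ref{square}, and choose the $\sigma_j$ so that the $\rho_{\sigma_jx'}(\gamma^2)$ meet every class.

Let $M_1$ be generated over $k_xk_{x'}(x')$ by the fibers of $W$ at the points $\sigma_jx'$. It is Galois over $k_{x'}(x')$, hence stable under $\gamma^2$. So $M=M_1\cdot\gamma(M_1)$ is stable under $\gamma$. By Lemma~\ref{rec} (3), its degree is at most $\Delta(x')^{O(1)}$.

Let $\mathfrak n$ be the product of $2Nn_0d_k\Delta(x)\Delta(x')$ and of the primes above which some $\sigma_jx'$ reduces outside $\mathfrak V$. The sum of the logarithms of the latter primes is at most a constant times the degree of $x'$ times one plus its height. Thus $\log\mathfrak n\le\Delta(x')^{O(1)}\log\Delta(x)$. The field $M$ is unramified outside $\mathfrak n$, so Hensel's bound for the different gives an estimate of the same form for $\log|d_M|$. Lemma~\ref{cheb} now provides a prime $p\nmid\mathfrak n$ of the stated size and a place $\grP\mid p$ whose Frobenius $\Fr$ restricts to $\gamma$ on $M$. This place is admissible for both points, and $\Fr^2\in\calN_x$ by Lemma~\ref{rec} (1).

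Suppose that $\tau_jx$ and $\sigma_jx'$ have the same reduction, with $\tau_j\in G_x^m$. This reduction lies in $\mathfrak V$, so $\tau_jx\in V$ and hence $x\in V$. Reduction identifies the two fibers of $W$, compatibly with $Q$ and $\Fr^2$. Therefore $\rho_{\tau_jx}(\Fr^2)$ is conjugate to $\rho_{\sigma_jx'}(\gamma^2)$ for every $j$.
\end{proof}

\subsection{Small points on Hilbert modular subvarieties}
When $\Delta^+(x)$ is very small compared with $\Delta(x)$, the orbit of $x$ need not meet the reduction of a fixed point. We then pass through an intermediate point.

\begin{lemma}\label{small}
For every Weyl CM point $x$ there is a Weyl CM point $x'$ with $O_{x'}^+\simeq O_x^+$ and $\Delta(x')\le\Delta^+(x)^{O(1)}$, with the following property. For each $\sigma\in G_{x'}^2$ there is an $O_x^+$-linear isomorphism $\wh TA_x\simeq\wh TA_{\sigma x'}$ preserving Weil pairings and level structures.
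\end{lemma}
\begin{proof}
Put $F=K^+$, $d=\Delta^+(x)$ and $\Lambda=H_1(A_x,\Z)$. We have $dO_F\subset O_x^+$, and $O_F\Lambda\simeq O_F\oplus\mathfrak a$ for an integral ideal $\mathfrak a$ of norm at most $d$. So we may identify $\Lambda\otimes\Q$ with $F^2$ in such a way that $eO_F^2\subset\Lambda\subset O_F^2$ for a positive integer $e\le d^2$. The Riemann form is $\operatorname{Tr}_{F/\Q}(\theta\det)$ for some $\theta\in F^\times$.

By Lemma~\ref{cheb} there is an odd prime $\ell\le d^{O(1)}$ that splits completely in $F$. Choose a totally positive $\beta\in O_F$, prime to $\ell$ and with conjugates at most $d^{O(1)}$, such that $-\beta$ is a nonsquare at exactly one prime above $\ell$. The Galois group of the Galois closure of $K'=F(\sqrt{-\beta})$ surjects onto $\mathfrak S_g$ and contains a single sign change. It is therefore $(\Z/2\Z)^g\rtimes\mathfrak S_g$.

Let $\sqrt{-\beta}$ act on $F^2$ by $\left(\begin{smallmatrix}0&-\beta\\1&0\end{smallmatrix}\right)$. At each real place of $F$, one of $\pm\sqrt{-\beta}/\sqrt\beta$ is a complex structure for which the Riemann form is positive. With the same lattice, form and level structure, this defines a Weyl CM point $x'$. Its endomorphism ring contains $eO_F[\sqrt{-\beta}]$ and meets $F$ in $O_x^+$. This gives the bound on $\Delta(x')$ and the isomorphism for $\sigma=1$.

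If $\sigma$ is the image of $\sigma_1^2$ with $\sigma_1\in\Gamma_{k_{x'}}$, compose with $\omega(\sigma_1)^{-1}\sigma_1^2:\wh TA_{x'}\to\wh TA_{\sigma x'}$, where $\omega$ is the cyclotomic character. This preserves the pairing. It preserves the level structure because $\omega(\sigma_1)\equiv1\pmod N$.
\end{proof}

\begin{prop}\label{all}
Every Weyl CM point $x$ with $\Delta^+(x)$ sufficiently large is $m$-full.
\end{prop}
\begin{proof}
Since $\Delta^+(x)\le\Delta(x)^{O(1)}$, the number $\Delta(x)$ is also large. Let $C$ be as in Theorem~\ref{surj}.

\emph{Case 1: $\log\Delta^+(x)\ge(\log\log\Delta(x))^{C+1}$.} Apply Proposition~\ref{transfer} with $x'$ a fixed point given by Proposition~\ref{base}. Then $\log p\ll\log\log\Delta(x)$, so Theorem~\ref{surj} applies with $E=\Q$ and some $s\ll\log\log\Delta(x)$. By Lemma~\ref{red} (2), each $\sigma_jx'$ has the same reduction as a point of $G_x^mx$. Thus $x$ is $m$-full.

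\emph{Case 2: $\log\Delta^+(x)<(\log\log\Delta(x))^{C+1}$.} Take $x'$ from Lemma~\ref{small}. The number $\Delta^+(x')=\Delta^+(x)$ is large and $\Delta(x')\le\Delta^+(x')^{O(1)}$. So $x'$ falls under Case 1 and is $m$-full. Proposition~\ref{transfer} gives $\log p\ll(\log\log\Delta(x))^{C+1}$. Theorem~\ref{surj} now applies with $E=K^+$ and some $s\ll(\log\log\Delta(x))^{C+1}$, because then $s^C\le\log\Delta(x)$. By Lemmas~\ref{small} and \ref{red} (3), the reduction of each $\sigma_jx'$ lies in the image of $X_{K^+}$. Again $x$ is $m$-full.
\end{proof}

\subsection{End of the proof}\label{sec:end}
Part (1) follows from part (2) for $V$ and the permutation representation on the fiber of $\pi$, since its hypothesis says that $C_V$ is transitive on that fiber. In part (2) we may assume that $Y=V$. Indeed, the representation induced to $\pi_1(V)$ has kernel contained in $\ker\rho\subset\pi_1(Y)$, and $C_Y\subset C_V$.

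Suppose first that $\rho$ has finite image, and put $Q=\rho(C_V)$. The group $C_V$ is the intersection of the open subgroups $\pi_1((V\times_SS_M)_{k'})$, where $k'\supset k(\zeta_M)$ is finite Galois over $\Q$. By compactness one of them has image $Q$. Apply Proposition~\ref{all} and Lemma~\ref{full} at level $M$ over $k'$, to a lift of $x$. They show that $x\in V$ and that the subgroup $\Gamma_{(k'\wt K)^{\ab}}$ of $\Gamma_{k_x^{\ab}}$ has image $Q$.

For general $\rho$ we use Serre's Frattini argument \cite[\S10.6]{Se}. Enlarge $k$ so that $V(k)$ contains a Weyl CM point $x_0$ with $k_{x_0}=k$, and let $\rho_0$ be the specialization of $\rho$ at $x_0$. Let $B_x$ be the image of $\Gamma_{k_x^{\ab}}$ under the specialization at $x$. All torsion points of $A_x$ and $A_{x_0}$ are rational over $k_x^{\ab}$. So the sections at $x$ and $x_0$ induce the same map from $\Gamma_{k_x^{\ab}}$ to $\pi_1(V)/C_V\subset\GSp_{2g}(\wh\Z)\times\Gamma_k$. Hence
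\[ L_x:=B_x\,\rho(C_V)=\rho_0(\Gamma_{k_x^{\ab}})\,\rho(C_V). \]
The group $\rho_0(\Gamma_{k_x^{\ab}})$ is the closed commutator subgroup of $\rho_0(\Gamma_{k_x})$. The latter has index at most $2^gg!$ in the topologically finitely generated group $\rho_0(\Gamma_k)$. So only finitely many groups $L_x$ occur.

Each $L_x$ is a compact $\ell$-adic Lie group, so its Frattini subgroup is open. Choose an open normal subgroup $\Omega$ of $\rho(\pi_1(V))$ that meets every $L_x$ inside its Frattini subgroup. The finite case, applied modulo $\Omega$, gives $B_x(\Omega\cap L_x)=L_x$ when $\Delta^+(x)$ is large. Therefore $B_x=L_x\supset\rho(C_V)$. \qed

\section{Abelian values, open images and curves of genus three}\label{sec:E}

\subsection{Abelian values of algebraic functions}

\begin{cor}
Let $f$ be an algebraic function on $S_{\Qbar}$. Suppose that there are Weyl CM points $x$, with $\Delta^+(x)$ unbounded, at which some branch of $f$ takes a value in $k_x^{\ab}$. Then $f$ is a Siegel modular function of some level.
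\end{cor}
\begin{proof}
Enlarge $k$ and choose $V$ so that the minimal polynomial of $f$ defines a finite \'etale cover of $V$. By Theorem~\ref{main} (2), the group $C_V$ fixes a point of its fiber. This group is normal in $\pi_1(V)$, which acts transitively, so it fixes every point. Hence $f\in\Qbar(S_M)$ for some $M$.
\end{proof}

\subsection{Open images}

\begin{cor}\label{open}
In Theorem~\ref{main} (2), suppose that the Lie algebra of $\rho(\pi_1(Y_{\Qbar}))$ is semisimple with no factor $\mathfrak{sp}_{2g}(\Q_\ell)$. Then $\rho(C_Y)$ is open in $\rho(\pi_1(Y_{\Qbar}))$.

In particular, let $B\to Y$ be a principally polarized abelian scheme of relative dimension $h\ne g$ whose geometric monodromy is open in $\Sp_{2h}(\Z_\ell)$. If $y$ lies above a Weyl CM point $x$ with $\Delta^+(x)$ sufficiently large, then the $\ell$-adic Galois image of $B_y$ is open in $\GSp_{2h}(\Z_\ell)$, and its Mumford--Tate group is $\GSp_{2h}$.
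\end{cor}
\begin{proof}
Let $\mathfrak h$ be the Lie algebra of $\rho(\pi_1(Y_{\Qbar}))/\rho(C_Y)$; it is semisimple. An open subgroup of this Lie group is a quotient of an open subgroup $\prod_qU_q$ of $\Sp_{2g}(\wh\Z)$. For $q\ne\ell$ the image of $U_q$ is finite and normal in that open subgroup, so it acts trivially on $\mathfrak h$. Thus $\mathfrak h\simeq\ad\mathfrak h$ is a quotient of $\mathfrak{sp}_{2g}(\Q_\ell)$, and $\mathfrak h=0$.

For $B_y$, the Galois image now contains an open subgroup of $\Sp_{2h}(\Z_\ell)$, and its multiplier is the cyclotomic character. By Deligne's theorem on absolute Hodge cycles \cite{DMOS}, an open subgroup of this image lies in the Mumford--Tate group.
\end{proof}

So $B_y$ satisfies the Mumford--Tate conjecture and lies on no proper special subvariety of $\calA_h$, whether of PEL type or not. This verifies the prediction of the Zilber--Pink conjecture for the image of $Y$ in $\calA_g\times\calA_h$ at points whose first coordinate is a Weyl CM point: those whose second coordinate is not Hodge generic are not Zariski dense.

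\subsection{Plane quartics}
Let $g=3$ and let $N\ge4$ be even. Let $Y$ be the moduli space of smooth plane quartics with level-$N$ structure. The Torelli map makes $Y$ an \'etale double cover of an open subset of $S$. This cover ramifies along the hyperelliptic divisor, so Theorem~\ref{main} (1) applies. Suppose that a quartic has Weyl CM Jacobian $x$ with $\Delta^+(x)$ large. Then the curve with its level structure has no model over an abelian extension of $\wt K$, although its Jacobian has one.

Each nonzero $2$-torsion point gives a Prym map $Y\to\calA_2$. This map is dominant, so its monodromy has finite index in $\Sp_4(\Z)$. By Corollary~\ref{open}, for each $\ell$ and for $\Delta^+(x)$ large, all $63$ Prym surfaces of such a CM curve have open Galois image in $\GSp_4(\Z_\ell)$.

\begin{question}
Does Theorem~\ref{main} hold for all CM points outside finitely many proper special subvarieties, on every Shimura variety? Our method would require versions of Theorem~\ref{surj} and of Lemmas~\ref{red} and \ref{small} for an arbitrary special subvariety.
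\end{question}

\end{document}
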